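\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage{hyperref}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem*{theoremn}{Theorem}
\newtheorem*{corollaryn}{Corollary}
\newtheorem*{question}{Question}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Mb}{\overline{\mathcal{M}}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Mc}{\overline{M}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\bu}{\bullet}

\begin{document}

\begin{abstract}
We classify the morphisms $\Mb_{g,n}\to\Mb_{h,m}$ between moduli stacks of stable pointed curves, and more generally the morphisms from a product of such stacks, for all $g,n,h,m$ and over an algebraically closed field of any characteristic. Each of them is obtained by gluing constant curves, Frobenius twists of forgetful morphisms and, in genus zero and one, families pulled back from $\Mb_{0,4}$ and $\Mb_{1,1}$. In particular $\Aut(\Mb_{g,n})\cong S_n$ in every characteristic when $2g-2+n\geq 3$. In the same range, every surjective endomorphism of the complex coarse moduli space $\Mc_{g,n}$ is a permutation of the markings.
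\end{abstract}

\title[Morphisms between moduli stacks of stable curves]{Morphisms between moduli stacks of stable curves in every genus and characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}
The moduli stacks $\Mb_{g,n}$ of stable pointed curves come with many natural morphisms: one can permute or forget marked points, and one can glue curves along them. In positive characteristic there is also the Frobenius endomorphism $F$, which sends a curve $C$ to $C^{(p)}$. A morphism to $\Mb_{h,m}$ is a family of stable curves, so the following question asks for all the ways of constructing a stable curve functorially from another one.
\begin{question}
What are the morphisms $\Mb_{g,n}\to\Mb_{h,m}$?
\end{question}
Over $\mathbb{C}$ the invertible ones are known. \textit{A. Bruno} and \textit{M. Mella} \cite{BM} proved that $\Aut(\Mc_{0,n})\cong S_n$ for $n\geq 5$, and that dominant morphisms $\Mc_{0,n}\to\Mc_{0,m}$ with connected fibers are forgetful. \textit{A. Massarenti} \cite{Ma}, using the work of \textit{A. Gibney, S. Keel} and \textit{I. Morrison} \cite{GKM} on fibrations, proved that $\Aut(\Mb_{g,n})\cong\Aut(\Mc_{g,n})\cong S_n$ whenever $2g-2+n\geq 3$. \textit{B. Fantechi} and \textit{Massarenti} \cite{FM} extended this to any field for $g=0$, and to odd characteristic for $n\geq 1$, $(g,n)\neq(2,1)$.

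We answer the Question with no hypothesis on the morphism, on the numbers $g,n,h,m$, or on the characteristic. Write $\pi_I$ for the forgetful morphism retaining an ordered subset $I$ of the markings, and $\xi_\Gamma:\prod_v\Mb_{h_v,m_v}\to\Mb_{h,m}$ for the gluing morphism of a stable graph $\Gamma$. In characteristic zero put $F=Id$.

\begin{theoremn}
Let $X$ be a finite product of moduli stacks of stable pointed curves over an algebraically closed field. Any morphism $f:X\to\Mb_{h,m}$ is isomorphic to $\xi_\Gamma\circ(f_v)_v$, where $\Gamma$ is the dual graph of its general fiber. Each $f_v:X\to\Mb_{h_v,m_v}$ is either constant, or the projection onto a factor $\Mb_{g,n}$ followed by one of these morphisms:
\begin{itemize}
\item[-] $F^e\circ\pi_I$, for some $e\geq 0$ and some $I$;
\item[-] if $g=0$, a morphism factoring through a forgetful morphism $\Mb_{0,n}\to\Mb_{0,4}$;
\item[-] if $g=1$, a morphism factoring through a forgetful morphism $\Mb_{1,n}\to\Mb_{1,1}$.
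\end{itemize}
\end{theoremn}

Conversely, any such data define a morphism. The last two cases cannot be removed: every family of stable curves over $\PP^1\cong\Mb_{0,4}$ or over $\Mb_{1,1}$ gives an example. The result on automorphisms is a very special case.

\begin{corollaryn}
Over any algebraically closed field, a dominant morphism $\Mb_{g,n}\to\Mb_{h,m}$ with $3h-3+m\geq 2$ is of the form $F^e\circ\pi_I$. In particular $\Aut(\Mb_{g,n})\cong S_n$ if $2g-2+n\geq 3$, while $\Aut(\Mb_{1,2})$ and $\Aut(\Mb_2)$ are trivial.
\end{corollaryn}

For coarse moduli spaces the analogue of the Theorem is false when $h$ is large, see Remark \ref{false}. Over $\mathbb{C}$ we prove that every surjective endomorphism of $\Mc_{g,n}$ is a permutation if $2g-2+n\geq 3$ (Theorem \ref{coarse}). We do not treat coarse spaces in positive characteristic.

The corresponding problem for smooth complex curves has been studied through Teichm\"uller theory and mapping class groups, beginning with \textit{H. L. Royden} \cite{Ro}. By \cite{AS} and \cite{AAS}, non-constant holomorphic maps $\M_{g,n}\to\M_{h,m}$ are forgetful for $g\geq 6$ and $h\leq 2g-2$. \textit{R. De Pool} and \textit{J. Souto} \cite{DS} reached $g\geq 4$ and $h\leq 3\cdot 2^{g-3}$, building on the classification in \cite{DP} of the homomorphisms that preserve multitwists. These results do not apply to our Question even over $\mathbb{C}$, because a morphism of the compactifications may send smooth curves to singular ones. Our proof does not use Teichm\"uller theory. It rests on intersection theory, in the spirit of a question of \textit{G. Farkas} \cite[Question 4.6]{Fa}.

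The core of the proof is the case $g\leq 1$, from which the higher genera follow by induction. The nodes of a generically smooth family form an immersed divisor in the base, with nef conormal bundle. We show that this bundle is numerically non-trivial on each connected component as soon as the family has at least two moduli. In genus zero and one the boundary supports an ample divisor, and this lets us control the singular fibers from the boundary.

For $g\geq 2$ we restrict the family to the divisor of irreducible nodal curves. Its normal bundle has positive degree on a movable curve class, and this forces the family to be determined by its restriction. The movable class is a power of a $\psi$ class, a device used by \textit{R. Pandharipande} \cite{Pa} to bound slopes of divisors.

Section \ref{NP} fixes the notation and contains lemmas on descent, on families over $\PP^1$ and on pencils. In Section \ref{nodes} we study the locus of nodes. Section \ref{low} treats genus zero and one, and Section \ref{high} the remaining genera. Section \ref{sectioncoarse} concerns the coarse moduli spaces.

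\section{Notation and Preliminaries}\label{NP}
The ground field $k$ is algebraically closed of characteristic $p\geq 0$. When $F^e$ appears we write $q=p^e$, with $q=1$ if $p=0$.

\subsubsection*{Families and forgetful morphisms}
A \textit{family} over an irreducible stack $X$ is a morphism $f:X\to\Mb_{h,m}$, considered up to isomorphism. It is \textit{generically smooth} if its image meets the interior $\M_{h,m}$. We write $\dim f$ for the dimension of its image in $\Mc_{h,m}$, and we say that $f$ \textit{contracts} a substack whose image there is a point. If $h\geq 1$ we denote by $f_0$ the composition of $f$ with the forgetful morphism to $\Mb_h$, or to $\Mb_{1,1}$ when $h=1$.

Put $N=\{1,\dots,n\}$, and let $\pi^i$ be the morphism forgetting the marking $i$. The Frobenius commutes with forgetful and gluing morphisms, and $(F^e)^*$ multiplies the tautological divisor classes by $q$.

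\begin{Definition}
A family over $\Mb_{g,n}$ is \textit{standard} if it is of the form $F^e\circ\pi_I$. We say that $\Mb_{g,n}$ has \textit{property} (T) if every generically smooth family over it is constant, is standard, or factors through a forgetful morphism to $\Mb_{0,4}$ or $\Mb_{1,1}$.
\end{Definition}

\subsubsection*{Boundary and divisor classes}
Gluing morphisms are representable, finite and unramified. By the restriction of a family to a boundary divisor we mean its pull-back to the source $Y$ of the corresponding gluing morphism. The conormal bundle of $Y$ is the sum of the $\psi$ classes at the two glued points. We use the usual classes $\lambda,\psi_i,\delta_{irr},\delta_{i,S}$ and $\kappa=12\lambda-\delta+\sum\psi_i$. The following facts hold in every characteristic.
\begin{itemize}
\item[(a)] The class $\kappa$ is ample \cite{Co}. So $f$ contracts a complete curve if and only if $f^*\kappa$ has degree zero on it. For $g\leq 1$ the class $\kappa$ is a combination of all the boundary divisors with positive coefficients \cite[Theorem 2.2]{AC}.
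\item[(b)] The class $\psi_i$ is nef, and has positive degree on every complete curve meeting the interior \cite[Theorem 0.4]{Ke}.
\item[(c)] The class $\lambda$ is nef. If $h\geq 1$ and $\lambda$ has degree zero on a generically smooth family $f$ over a complete curve, then $\dim f_0=0$. This follows from \cite[Theorem V.2.3]{FC} and the Torelli theorem.
\item[(d)] On $\Mb_g$ the vector bundle $\Omega(\log\delta)=\pi_*\omega_\pi^{2}$ is nef \cite[Theorem 4.3]{Ko}.
\end{itemize}
Recall also that a nef class $L$ on an $r$-dimensional projective variety is numerically trivial if $L\cdot A^{r-1}=0$ for an ample class $A$.

\subsubsection*{Simple connectedness}
The stacks $\Mb_{g,n}$ and their products have no non-trivial connected finite \'etale covers. Over $\mathbb{C}$ this holds because the pure mapping class group is generated by Dehn twists, which are loops around the boundary. It follows in general by specialization, since these stacks are smooth and proper over $\mathbb{Z}$.

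\begin{Lemma}\label{sc}
Let $X$ be a normal, connected, simply connected, proper Deligne-Mumford stack.
\begin{itemize}
\item[(i)] Two families over $X$ with isomorphic geometric fibers over a dense set of points are isomorphic.
\item[(ii)] Any family over $X$ is of the form $\xi_\Gamma\circ(f_v)_v$ with all the $f_v$ generically smooth.
\item[(iii)] If $f$ is generically smooth, $h\geq 1$ and $\dim f_0=0$, then $f$ is constant.
\end{itemize}
\end{Lemma}
\begin{proof}
A representable, finite, unramified and surjective morphism $T\to X$ has a section. Indeed, \'etale locally $T$ is a disjoint union of closed subschemes of $X$, and those with full support, taken with their reduced structure, form a non-empty finite \'etale cover. Applying this to the space of isomorphisms gives (i). Applying it to the base change of $\xi_\Gamma$, where $\Gamma$ is the graph of the general fiber, gives (ii).

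In (iii) the family $f_0$ is a product $C\times X$ by (i). The marked points define morphisms $X\to C$. These are constant because $X$ is simply connected and $C$ has positive genus.
\end{proof}

We call the $f_v$ the \textit{pieces} of $f$. Over any normal base the same decomposition exists after a finite \'etale base change.

\begin{Lemma}\label{descent}
A family $f$ over $\Mb_{g,n}$ which contracts one fiber of $\pi^i$ factors through $\pi^i$.
\end{Lemma}
\begin{proof}
By (a) it contracts all the fibers. Write $\pi^i:X\to X'$. The stack $X\times_{X'}X$ is normal. It is simply connected, since it receives a proper birational morphism from $\Mb_{g,n+1}$. By Lemma \ref{sc} the two pull-backs of $f$ to it are isomorphic. After composing with an automorphism of $f$ we may assume that the isomorphism is the identity on the diagonal. The cocycle condition holds on an open and closed substack of the connected stack $X\times_{X'}X\times_{X'}X$, and it holds on the diagonal. Hence it holds everywhere, and $f$ descends.
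\end{proof}

\subsubsection*{Families over the projective line}
The next lemma is due to \textit{A. Beauville} \cite{Be} over $\mathbb{C}$. For positive characteristic compare \cite{Sz} and \cite{Ng}. We include a proof.

\begin{Lemma}\label{three}
A family of genus $h\geq 1$ over $\PP^1$ which is smooth outside three points is constant.
\end{Lemma}
\begin{proof}
By Lemma \ref{sc} it is enough to consider the family $\mathcal{C}\to\PP^1$ given by $f_0$. We first show that all its fibers are of compact type. For $\ell\neq p$ the local system $R^1\mathbb{Q}_\ell$ on the smooth locus is semisimple \cite[Corollaire 3.4.13]{De}. Let $V$ be a complement of its constant part. The three local monodromies $T_i$ are tame and satisfy $(T_i-1)^2=0$, so $\rk(T_i-1)\leq\frac12\rk V$. The Grothendieck-Ogg-Shafarevich formula gives
$$0\leq h^1(\PP^1,j_*V)=\sum_i\rk(T_i-1)-2\rk V\leq-\tfrac12\rk V.$$
So the monodromy is trivial, and the fibers are of compact type. If $h=1$ the $j$-invariant has no poles and we are done.

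Let $h\geq 2$, and choose $\ell$ prime to the degree of some multisection. The sheaf $R^1\mathbb{Z}/\ell$ is constant, and $H^2(\PP^1,\mathbb{Z}/\ell)\to H^2(\mathcal{C},\mathbb{Z}/\ell)$ is injective. By the Leray spectral sequence there is an \'etale cover $\mathcal{C}'\to\mathcal{C}$ inducing on each fiber the maximal abelian \'etale cover of exponent $\ell$. Suppose that a fiber of $\mathcal{C}$ is singular. The leaves of its dual tree have positive genus, so the dual graph of its cover has no leaves, and contains a cycle. This contradicts the first paragraph applied to $\mathcal{C}'$.

Thus $f_0$ maps $\PP^1$ to $\M_h$. If it were non-constant, then after removing a power of Frobenius its differential would be a non-zero map from a nef bundle to $\mathcal{O}(-2)$, by (d). This is impossible.
\end{proof}

\subsubsection*{Pencils in genus zero and one}
Over $\mathbb{C}$ the following is contained in \cite{BM} and \cite[Theorem 0.9]{GKM}. The proof below works in any characteristic.

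\begin{Lemma}\label{pencil}
Let $g\leq 1$, and let $u$ be a morphism from $\Mc_{g,n}$ onto a projective curve. Then $u$ factors through a forgetful morphism to $\Mc_{0,4}$ or $\Mc_{1,1}$.
\end{Lemma}
\begin{proof}
Let $L$ be the pull-back of an ample class, and let $a_i$ be its degree on the fibers of $\pi^i$. By induction on $n$ it is enough to reach a contradiction when $\dim\Mc_{g,n}\geq 2$ and all the $a_i$ are positive.

Let $g=0$. A general fiber of the morphism forgetting $i$ and $j$ is the blow-up of $\PP^1\times\PP^1$ at $n-2$ points of the diagonal, indexed by $l\neq i,j$. Let $c_{ijl}$ be the degree of $L$ on the $l$-th exceptional curve. This curve parametrizes rational tails marked by $i,j,l$, so $c_{ijl}$ is symmetric in its indices. Since $L$ is nef, $0\leq c_{ijl}\leq\min(a_i,a_j)$ and $\sum_lc_{ijl}\leq a_i+a_j$. Since $L^2=0$,
$$2a_ia_j=\sum_lc_{ijl}^2\leq\min(a_i,a_j)(a_i+a_j)\leq 2a_ia_j.$$
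Hence all the $a_i$ have the same value $a$, each $c_{ijl}$ is $0$ or $a$, and each pair $\{i,j\}$ lies in exactly two triples with $c_{ijl}=a$.

Now restrict to $\delta_{0,\{i,j\}}\cong\Mc_{0,n-1}$. The degree of $L$ is $a-c_{ijl}$ on the curve obtained by moving the marking $l$, and $2a-\sum_lc_{ijl}=0$ on the curve obtained by moving the node. So exactly $n-4$ of these degrees are positive. By induction this number is $0$ or $4$, whence $n=8$. The number of triples with $c_{ijl}=a$ is then $2\binom82/3$, which is not an integer.

Let $g=1$. Restrict $u$ to the divisor $\Mc_{0,N\cup\{\bu,\star\}}$ of irreducible nodal curves, whose image contains fibers of every $\pi^i$. By the genus zero case the restriction is $R\circ\pi_K$, with $R$ non-constant, $|K|=4$ and $N\subseteq K$. The set $K$ is invariant under the exchange of $\bu$ and $\star$, so either $K=N$ or $n=2$.

If $K=N$, consider a cycle of two rational curves, the first of which carries $x_1,x_2,x_3$ and has its nodes at $0$ and $\infty$. Normalizing one node or the other, we find that $R$ takes the same value at the cross-ratios of $(x_1,x_2,x_3,0)$ and $(x_1,x_2,x_3,\infty)$. This is absurd, as these are independent functions.

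If $n=2$, the surface $\Mc_{1,2}$ is fibered over $\Mc_{1,1}$ with irreducible fibers and rational generic fiber, so its Picard number is two. The section $\delta_{0,N}$ has negative self-intersection. Therefore a nef class of square zero is a multiple of the fiber, and $a_i=0$.
\end{proof}

\section{The locus of nodes}\label{nodes}
Let $X$ be a smooth, connected, proper Deligne-Mumford stack with projective coarse space, and let $f$ be a generically smooth family over $X$. Let $Z\to X$ parametrize the nodes of the fibers, together with an ordering of their two branches. This is the base change of the disjoint union of the gluing morphisms with one edge, so it is finite and unramified.

A node $z\in Z$ over $x\in X$ has a smoothing parameter $t_z$. It is a non-zero function on an \'etale neighborhood of $x$, defined up to a unit, and near $z$ the stack $Z$ is the divisor $\{t_z=0\}$. We say that $z$ \textit{persists} along a germ through $x$ if $t_z$ vanishes on it. The conormal bundle of $Z$ is
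$$\nu=\psi'+\psi'',$$
the sum of the $\psi$ classes at the two branches. Both summands are nef by (b).

The local formal neighborhoods of $Z$ in $X$ glue to a smooth formal neighborhood, in which $Z$ is an embedded divisor. We compute intersection numbers there, as \textit{M. V. Nori} does for immersed curves in \cite{No}.

\begin{Proposition}\label{null}
If $\dim f\geq 2$, then $\nu$ is not numerically trivial on any connected component of $Z$.
\end{Proposition}
\begin{proof}
Call a connected component \textit{null} if $\nu$ is numerically trivial on it, and suppose that $Z_0$ is null. Take a finite cover of $X$ by a projective variety, cut it by general very ample divisors, and resolve. In this way we may assume that $X$ is a smooth projective surface.

For $z\in Z_0$ let $P_z$ be the component of the normalized fiber containing the first branch of $z$. Over a finite cover of the normalization of any irreducible component of $Z_0$ the family splits into pieces, and $\psi'$ is a $\psi$ class of one of them. It has degree zero, so by (b) all the fibers of that piece are isomorphic, hence smooth. Its fiber at $z$ is therefore $P_z$. Thus every node with a branch on $P_z$ persists along $(Z_0)_{red}$ near $z$. It follows that the pairs $(z,w)$, where $w$ is a node with first branch on $P_z$, form a finite \'etale cover $W$ of $Z_0$.

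This cover extends to the formal neighborhood of $Z_0$. On the resulting formal surface, $W$ is an effective divisor with $W\cdot W_i=0$ for every irreducible component $W_i$. The functions $t_w$ define a second effective divisor $G$, whose support contains $W$, and $G\cdot W_i=-\nu_w\cdot W_i\leq 0$. Write $G=G_1+G_2$, where $G_1$ is supported on $W$ and $G_2$ contains no $W_i$. Then
$$0\geq G\cdot W=G_2\cdot W\geq 0.$$
So $G_2$ does not meet $W$, and $\nu_w\cdot W_i=0$ for all $i$. This says that $(z,w)\mapsto w$ maps each connected component of $W$ onto a null component of $Z$.

Exchanging the two branches also preserves null components. Since the fibers of the family are connected, repeating the argument shows that every node over the image of $Z_0$ lies on a null component. Let $D$ be the push-forward of $Z_0$ to $X$. Over each irreducible component of $D$, every piece has a $\psi$ class of degree zero. By (b) the family contracts $D$, so $f^*\kappa\cdot D=0$. As $(f^*\kappa)^2>0$, the Hodge index theorem gives $D^2<0$.

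On the other hand, $D$ pulls back to an effective divisor on the formal neighborhood of $Z_0$, and $Z_0$ has degree zero on each of its own components. Hence $D^2=D\cdot Z_0\geq 0$, a contradiction.
\end{proof}

\begin{Corollary}\label{adj}
Suppose $\dim X=\dim f=2$, and let $C$ be the normalization of an irreducible component of $Z$. Then $\deg K_C<K_X\cdot C$.
\end{Corollary}
\begin{proof}
Let $Z_1$ be the component and write $Z=aZ_1+Z'$, with $Z'$ not containing $Z_1$. Then $aZ_1^2=-\nu\cdot Z_1-Z'\cdot Z_1\leq 0$. Equality would make $Z_1$ a null connected component, so $Z_1^2<0$. By adjunction $\deg K_C\leq K_X\cdot C+Z_1^2$.
\end{proof}

In the next proof, and in Section \ref{low}, we use the following facts about an elliptic curve $E$ over $k(j)$ with invariant $j$. It has endomorphism ring $\mathbb{Z}$. The Galois action on $E[\ell]$ is irreducible for every prime $\ell\neq p$ \cite{Ig}. If $p>0$, then $E$ is ordinary, and it has no \'etale subgroup of order $p$ because $j$ is not a $p$-th power.

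\begin{Proposition}\label{surfaces}
\begin{itemize}
\item[(i)] There is no generically smooth family $f$ over $\PP^1\times\PP^1$ with $\dim f=2$.
\item[(ii)] A generically smooth family $f$ over $\Mb_{0,5}$ or $\Mb_{1,2}$ with $\dim f=2$ is smooth over the interior.
\end{itemize}
\end{Proposition}
\begin{proof}
Every curve on $\PP^1\times\PP^1$ has anticanonical degree at least two, so $Z$ is empty by Corollary \ref{adj}. Then $f$ is constant on both rulings, by Lemma \ref{three} if $h\geq 1$ and because $\M_{0,m}$ is affine if $h=0$. This proves (i). On the del Pezzo surface $\Mb_{0,5}$ the only curves of anticanonical degree one are the ten boundary curves, so Corollary \ref{adj} proves (ii) in this case.

Let $X=\Mb_{1,2}$, the universal curve over $B=\Mb_{1,1}$. We have $K_B=-10\lambda$ and $K_X=-9\lambda$, and $\lambda$ has degree $\frac1{24}$ on $B$. Let $C$ be as in Corollary \ref{adj}, and suppose that it does not lie over the boundary. If $C$ lies over a smooth fiber of $X\to B$, then $\deg K_C\geq 0=K_X\cdot C$, which is excluded. So $C\to B$ is representable and finite, of some degree $d$, and
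\begin{equation}\label{ineq}
\deg K_C<-9d/24.
\end{equation}
The Hurwitz formula gives $\deg K_C\geq-10d_s/24$, where $d_s$ is the separable degree. Hence $C\to B$ is separable, and its ramification divisor has degree $r<d/24$.

The generic stabilizer of $C$ is contained in $\{\pm1\}$. If it has order two, then $\deg K_C\geq-1$, and $d\leq 2$ by \eqref{ineq}. If it is trivial, then $d$ is even, and $\deg K_C\geq-2$ gives $d\leq 5$. So $d\in\{1,2,4\}$.

If $d=1$, then $C$ is a section. It is invariant under $-1$, so it is a rational $2$-torsion point of the generic elliptic curve. Thus it is the zero section, which lies in the boundary.

If $d>1$ there is a ramification point, because $B$ is simply connected. Let $s$ be the order of its stabilizer, so that $r\geq 1/s$. Suppose $d=2$. For $p\neq 2$ we have $s\leq 12$. For $p=2$ we have $s\leq 24$ and the ramification is wild, so $r\geq 2/s$. In both cases $r\geq\frac1{12}$, a contradiction. Suppose $d=4$. Then $r<\frac16$ forces $s\geq 2$, and $\deg K_C\geq-2+(1-\frac1s)\geq-\frac32$ contradicts \eqref{ineq}.
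\end{proof}

\begin{Lemma}\label{product}
Let $X$ be a product of moduli stacks with property {\rm(T)}. Any generically smooth family $f$ over $X$ factors through the projection onto one factor.
\end{Lemma}
\begin{proof}
By Lemma \ref{sc} it is enough to show that $f$ cannot vary along two different factors. Fixing general points in the others, assume that $X=X_1\times X_2$ and that $f$ varies along both. The numerical class of $f^*\kappa$ on $X_1\times\{x\}$ does not depend on $x$, and so neither does the dimension of the image of $X_1\times\{x\}$.

If this dimension is at least two, the restriction of $f$ is standard for general $x$. Only finitely many standard families have the given numerical class, so one of them occurs for a dense set of $x$. Then $f$ does not vary along $X_2$, contrary to our assumption.

So the dimension is one, and the same holds for $X_2$. By (T) and (a), $f$ contracts the fibers of a product of forgetful morphisms $X_1\times X_2\to B_1\times B_2$, where each $B_i$ is $\Mb_{0,4}$ or $\Mb_{1,1}$. Choose sections $B_i\to X_i$ and surjections $\PP^1\to B_i$. We get a family over $\PP^1\times\PP^1$ with the same image as $f$, on which $\kappa$ is ample. This contradicts Proposition \ref{surfaces}.
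\end{proof}

\section{Morphisms from $\Mb_{0,n}$ and $\Mb_{1,n}$}\label{low}
We prove property (T) by induction on $n$. It is trivial in dimension at most one. The inductive step relies on the following proposition.

\begin{Proposition}\label{tame}
Let $X=\Mb_{g,n}$ with $g\leq 1$, and assume that the factors of its boundary divisors have property {\rm(T)}. Let $f$ be a generically smooth family over $X$ with $\dim f\geq 2$, and let $Y$ be a boundary divisor. Then the pieces of $f_{|Y}$ are smooth over the interior of $Y$. If the factors of $Y$ have genus zero, then $f^*\lambda$ is numerically trivial on $Y$.
\end{Proposition}
\begin{proof}
By Lemma \ref{product} each piece of $f_{|Y}$ is constant, or standard on a factor, or pulled back by a morphism $\rho:Y\to B$. Here $B$ is $\Mb_{0,4}$ or $\Mb_{1,1}$, and $\rho$ is a projection followed by a forgetful morphism. The second assertion follows from the first, since by Lemma \ref{three} all the non-constant pieces then have genus zero.

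If $d=\dim X=2$, the first assertion follows from Proposition \ref{surfaces}: the divisor $Z$ lies over the boundary, so any node over an interior point of $Y$ persists along $Y$.

Let $d\geq 3$, and let $Z_\partial\subseteq Z$ be the preimage of the boundary. Take $z\in Z_\partial$ over $x\in X$, and a point $y$ over $x$ of any boundary divisor $Y$. By the description of the pieces, one of the following holds near $y$.
\begin{itemize}
\item[(1)] The function $t_z$ vanishes on $Y$, or on a branch of the boundary of $Y$.
\item[(2)] The node $z$ belongs to a piece pulled back by some $\rho$, the point $\rho(y)$ is in the interior of $B$, and the zero set of $t_z$ on $Y$ is the fiber of $\rho$.
\end{itemize}
In case (1), $t_z$ vanishes on the stratum of $X$ through $x$. In case (2) it does not, because $\rho$ maps the stratum through $y$ onto the interior of $B$. So the alternative depends only on $z$, and not on $(Y,y)$.

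Let $T\subseteq Z_\partial$ be the set of nodes of type (2). We must show that $T$ is empty. Its preimage in each $Z\times_XY$ is open and closed, and it is a finite disjoint union of fibers of morphisms $\rho$. Along each of these fibers the piece containing the node is constant. Hence $T$ is open and closed in $Z_\partial$, and $\nu$ is numerically trivial on $T$.

Suppose that a connected component $Z_0$ of $Z$ meets $T$. By (a), $Z_\partial$ is the support of the pull-back of an effective ample divisor. The irreducible components of $Z_0$ have dimension $d-1\geq 2$, so each of them meets $Z_\partial$ in a connected set. If two of them intersect, they do so in dimension $d-2\geq 1$, since locally they are divisors in $X$. Their intersection therefore meets $Z_\partial$. It follows that $Z_0\cap Z_\partial$ is connected, and so it is contained in $T$.

Thus the nef class $\nu$ is numerically trivial on an ample divisor of each irreducible component of $Z_0$. These components have dimension at least two, so $\nu$ is numerically trivial on $Z_0$. This contradicts Proposition \ref{null}.
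\end{proof}

\begin{Theorem}\label{g0}
The stack $\Mb_{0,n}$ has property {\rm(T)}.
\end{Theorem}
\begin{proof}
Let $f$ be generically smooth. If $\dim f\leq 1$ we conclude by Lemmas \ref{pencil} and \ref{descent}. Assume $\dim f\geq 2$. By Proposition \ref{tame} and (a), the nef class $f^*\lambda$ is trivial on an ample divisor, hence numerically trivial. By (c) and Lemma \ref{sc}(iii) we get $h=0$.

Let $u:\Mb_{0,n}\to\PP^1$ be a non-constant cross-ratio of four markings of the family. By Lemma \ref{pencil} we have $u=R\circ\pi_K$ with $|K|=4$. Choose a boundary divisor $Y=\delta_{0,\{i,j\}}$ with $j\notin K$. Its interior maps onto $\M_{0,4}$ under $\pi_K$. The function $u_{|Y}$ is a cross-ratio of four markings of one piece, so by Proposition \ref{tame} it omits $0,1,\infty$ on the interior of $Y$. Hence $R^{-1}\{0,1,\infty\}\subseteq\{0,1,\infty\}$, and by the Hurwitz formula $R$ has separable degree one. Therefore
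$$u=[a,b,c,d]^q,$$
where $K=\{a,b,c,d\}$ and $[a,b,c,d]$ is the coordinate of $x_d$ when $x_a,x_b,x_c$ are placed at $\infty,0,1$. For the moment $q$ may depend on $u$. We call $K$ the support of $u$. The symbol $[a,b,c,d]$ is invariant exactly under the Klein four-group, so any element of the support can be written last.

In particular $f$ is smooth over $\M_{0,n}$. Place its first three markings at $\infty,0,1$. The others are functions $y_4,\dots,y_m$ on $\M_{0,n}$ which omit $0,1,\infty$ and are pairwise distinct at every point. A non-constant one takes all the remaining values, so none of them is constant. We claim:
\begin{itemize}
\item[$(*)$] if $y=[a,b,c,l]^q$ and $y'$ are two of these functions, and $l$ is not in the support of $y'$, then $y'=[a,b,c,d]^q$ for some $d$.
\end{itemize}
Indeed, when only $x_l$ moves, $y'$ is constant and $y$ takes every value except $0,1,\infty$ and the numbers $[a,b,c,d]^q$ with $d\neq a,b,c,l$. So at each point $y'$ equals one of these numbers, and by irreducibility the same $d$ works everywhere.

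Since $\dim f\geq 2$, two of the functions have different supports. By $(*)$ they are of the form $y=[a,b,c,l]^q$ and $y'=[a,b,c,d]^q$. Let $y''$ be a third one. If its support omits $l$ or $d$, then $y''=[a,b,c,d'']^q$ for some $d''$, again by $(*)$.

Suppose instead that its support contains both, and write $y''=[a',b',c',l]^{q'}$. By $(*)$ we get $y'=[a',b',c',d']^{q'}$. So $q'=q$, and $(a',b',c',d')$ is a Klein permutation of $(a,b,c,d)$, non-trivial because $d\in\{a',b',c'\}$. With $x_a,x_b,x_c$ at $\infty,0,1$ we then have $y=x_l^q$ and $y''=\tau(x_l)^q$, where $\tau$ is a projectivity permuting $x_a,x_b,x_c,x_d$ and fixing none of them. Placing $x_l$ at a fixed point of $\tau$ gives a point of $\M_{0,n}$ where $y=y''$, which is impossible.

Hence $y_j=[a,b,c,d_j]^q$ for all $j$, and $f$ is standard by Lemma \ref{sc}(i).
\end{proof}

\begin{Theorem}\label{g1}
The stack $\Mb_{1,n}$ has property {\rm(T)}.
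\end{Theorem}
\begin{proof}
Let $X=\Mb_{1,n}$ and let $\pi:X\to\Mb_{1,1}$ retain the first marking. As before we may assume $\dim f\geq 2$. Then $h\geq 1$, since otherwise all the cross-ratios of the family would factor through $\pi$ by Lemma \ref{pencil}.

By Proposition \ref{tame} the nef class $f^*\lambda$ is numerically trivial on $\delta_{irr}$. This is a fiber of $\pi$, so $f^*\lambda$ is trivial on all the fibers. By (c) and Lemma \ref{descent} we get $f_0=f'\circ\pi$ for a family $f'$ over $\Mb_{1,1}$.

Let $E$ be an elliptic curve with invariant $j$ over $K=k(j)$, and put $E'=f'(E)$. The fiber $X_K$ of $\pi$ maps birationally onto $E^{n-1}$. The markings of $f$ are morphisms $y_1,\dots,y_m:X_K\to E'$, not all constant because $\dim f\geq 2$. So $h=1$, and $E'$ is isogenous to $E$.

Let $\varphi$ generate $\Hom_K(E,E')\cong\mathbb{Z}$. Write it as the Frobenius isogeny $E\to E^{(q)}$ followed by a separable isogeny $\varphi_s$. If a prime $\ell\neq p$ divided $\deg\varphi_s$, then $\varphi$ would kill $E[\ell]$ and be divisible by $\ell$. If $p$ divided $\deg\varphi_s$, then $q>1$ and $\varphi_s$ would factor through the Verschiebung, so $\varphi$ would be divisible by $p$. Hence $\varphi_s$ is an isomorphism. For any two markings $y,y'$ of $f$ we can therefore write, in $E^{(q)}$,
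\begin{equation}\label{diff}
y-y'=\sum_{i\in N}a_i\,x_i^{(q)}+c,\qquad a_i\in\mathbb{Z},\quad\sum a_i=0,\quad c\in E^{(q)}(K).
\end{equation}

Suppose that $a_S=\sum_{i\in S}a_i\neq 0$ for some $S\subset N$. Map $\Mb_{1,2}$ to $X$ by replacing its two markings $x,x'$ by the sets $S$ and $N\setminus S$, attaching a fixed rational tail whenever the set has more than one element. Pull back $f$ and retain only $y,y'$. We obtain a dominant morphism $\Mb_{1,2}\to\Mb_{1,2}$ with $y-y'=a_S(x-x')^{(q)}+c$. By Proposition \ref{surfaces} this expression vanishes only for $x=x'$. Since isogenies are surjective, and $E$ has points of every prime order over $\overline{K}$, we get $c=0$ and $a_S=\pm1$.

So if the vector $(a_i)$ is non-zero, all its partial sums lie in $\{0,\pm1\}$, and \eqref{diff} reads $y-y'=x_i^{(q)}-x_l^{(q)}$ for some $i\neq l$. The vector $(a_i)$ cannot be zero for two different markings $y,y'$. Otherwise choose $y''$ with $y''-y$ non-constant. Then $y''-y$ and $y''-y'$ have the same non-zero vector, both have $c=0$, and so $y=y'$.

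Thus the differences $y_r-y_1$, $r\geq 2$, correspond to roots $e_i-e_l$ of $A_{n-1}$ whose pairwise differences are again roots. Such roots all have the same $l$ or all have the same $i$. Up to a translation and a sign, $(y_1,\dots,y_m)$ is then $(x_i^{(q)})_{i\in I}$ for an ordered subset $I$. By Lemma \ref{sc}(i), $f$ is standard.
\end{proof}

\section{Morphisms from $\Mb_{g,n}$ for $g\geq 2$}\label{high}
Let $X=\Mb_{g,n}$ with $g\geq 2$, and let $f$ be a generically smooth family over $X$. Consider the gluing morphism
$$\xi:Y=\Mb_{g-1,N\cup\{\bu,\star\}}\longrightarrow X.$$
We argue by induction on $g$, starting from Theorem \ref{g1}, so $Y$ has property (T). The image of a general fiber of $\pi^i$ on $Y$, for $i\in N$, is a fiber of $\pi^i$ on $X$. By Lemma \ref{descent}, if $f\circ\xi$ factors through $\pi^i$ then so does $f$.

\begin{Lemma}\label{witten}
Let $\gamma\geq 1$, and consider the curve class $\theta=\psi_\bu^{3\gamma-2}$ on $\Mb_{\gamma,\{\bu,\star\}}$. It is a limit of complete intersections of ample classes, it has degree zero on all boundary divisors other than $\delta_{irr}$, and
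$$(\psi_\bu+\psi_\star-\delta_{irr})\cdot\theta<0.$$
\end{Lemma}
\begin{proof}
The first claim holds because $\psi_\bu$ is nef. On a boundary divisor other than $\delta_{irr}$, the factor containing $\bu$ has dimension less than $3\gamma-2$, which gives the second.

Intersection numbers do not depend on the characteristic, and $\langle\tau_{3\gamma-2}\rangle_\gamma=w_\gamma:=1/(24^\gamma\gamma!)$, see \cite{FP}. The string and dilaton equations give
$$\psi_\bu\cdot\theta=w_\gamma,\qquad\psi_\star\cdot\theta=(2\gamma-1)w_\gamma,\qquad\delta_{irr}\cdot\theta=\tfrac12\langle\tau_{3\gamma-2}\tau_0^3\rangle_{\gamma-1}=\tfrac12w_{\gamma-1}=12\gamma w_\gamma.$$
The degree in question is $-10\gamma w_\gamma$.
\end{proof}

Let $A$ be the set of nodes of the general fiber of $f\circ\xi$. By Lemma \ref{sc}(ii) each $a\in A$ extends to a node of every fiber over $Y$. Locally $t_a=s^{m_a}u$, where $s$ is an equation of the branch $Y$ and $u$ is not divisible by $s$. The functions $u_{|Y}$ define an effective divisor $E_a$ on $Y$, and comparing conormal bundles gives
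\begin{equation}\label{Ea}
E_a=m_a(\psi_\bu+\psi_\star)-\nu_a,\qquad\text{with $\nu_a$ nef.}
\end{equation}

Let $\Delta_{00}\subset X$ be the locus of irreducible curves with two nodes. At its points the boundary has two branches, each of which is the image of a germ of $Y$ at a point of $\delta_{irr}$.

\begin{Lemma}\label{share}
No node over a general point of $\Delta_{00}$ persists along both branches.
\end{Lemma}
\begin{proof}
For $a\in A$ let $e_a$ be the order of vanishing of $t_a$ along the second branch, at a general point of $\delta_{irr}\subset Y$. Suppose $e_a>0$. Seen from the second branch, the node is some $b\in A$ with $m_b=e_a$ and $e_b=m_a$. Exchanging $a$ and $b$ if necessary, assume $e_a\geq m_a$. Then $E_a\geq m_a\delta_{irr}$.

For $\emptyset\neq S\subseteq N$ take a general point of $\delta_{irr}\cap\delta_{0,S\cup\{\bu\}}\subset Y$. At its image the boundary of $X$ has three branches $s_1,s_2,s_3$, where $s_1$ defines $Y$, and $s_2,s_3$ cut out $\delta_{0,S\cup\{\bu\}}$ and $\delta_{irr}$ on $Y$. The general points of both $\{s_1=s_3=0\}$ and $\{s_2=s_3=0\}$ lie in $\Delta_{00}$. The first of these loci shows that our node persists along $\{s_3=0\}$, where it is some $b'\in A$ with $e_{b'}=m_a$. The second then shows that $t_a$ is divisible by $s_2^{m_a}$. The same applies to $\star$, so
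$$E_a\geq m_a\Big(\delta_{irr}+\sum_{S\neq\emptyset}\big(\delta_{0,S\cup\{\bu\}}+\delta_{0,S\cup\{\star\}}\big)\Big).$$
Let $\pi:Y\to\Mb_{g-1,\{\bu,\star\}}$ be the forgetful morphism. We have $\pi^*\psi_\bu=\psi_\bu-\sum_S\delta_{0,S\cup\{\bu\}}$, and likewise for $\star$. By \eqref{Ea}, the class $\pi^*(\psi_\bu+\psi_\star-\delta_{irr})$ is the sum of a nef class and an effective one. So it has non-negative degree on $\pi^*\theta\cdot\kappa^n$, contradicting Lemma \ref{witten}.
\end{proof}

\begin{Lemma}\label{degenerate}
Suppose that every piece of $f\circ\xi$ is constant or, when $g=2$, pulled back from $\Mb_{1,1}$. Then $f$ is constant.
\end{Lemma}
\begin{proof}
The family $f$ factors through $\Mb_g$, so we may assume $n=0$.

Suppose first that $f\circ\xi$ is constant and $f$ is not. Pulling back a suitable function from $\Mc_{h,m}$, we get a non-zero regular function on a neighborhood of $\xi(Y)$, vanishing along $\xi(Y)$ to some order $r\geq 1$. Its leading coefficient is a non-zero section of $r(\psi_\bu+\psi_\star)$ on $Y$ which vanishes to order at least $r$ along $\delta_{irr}$. This contradicts Lemma \ref{witten}.

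Now let $g=2$ and let $f\circ\xi$ be non-constant. Consider the boundary divisor $D=\Mb_{1,1}\times\Mb_{1,1}$, and write $\infty$ for the nodal cubic. The curves $\{\infty\}\times\Mb_{1,1}$ and $\Mb_{1,1}\times\{\infty\}$ have the same image in $X$ as the section $\delta_{0,\{\bu,\star\}}$ of $Y\to\Mb_{1,1}$. At a general point of this section the pieces of $f\circ\xi$ are smooth, so every node there persists along $Y$. A node persisting along $D$ would therefore persist along both branches of $\xi(Y)$ through $(\infty,\infty)$, contradicting Lemma \ref{share}. So $f_{|D}$ is generically smooth. It varies along both factors, which contradicts Lemma \ref{product}.
\end{proof}

\begin{Proposition}\label{restriction}
If $f$ is non-constant, then $h=g$ and $f\circ\xi\cong F^e\circ\pi_I\circ\xi$ for some $e$ and some ordered subset $I\subseteq N$.
\end{Proposition}
\begin{proof}
By Lemma \ref{degenerate}, $f\circ\xi$ has a standard piece $P=F^e\circ\pi_J$ with $(g-1,|J|)\neq(1,1)$. Let $Y_2=\Mb_{g-2,N\cup\{\bu,\star,\bu',\star'\}}$. The gluing morphism $Y_2\to X$ factors through $Y$ in two ways: by $\eta$, which glues $\bu'$ to $\star'$, and by $\eta'$, which glues $\bu$ to $\star$. So the general fiber $C$ of the family over $Y_2$ has two distinguished sets of nodes $A$ and $A'$, coming from $Y$ through $\eta$ and $\eta'$. They are disjoint by Lemma \ref{share}.

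Through $\eta$, the piece $P$ gives an irreducible component $C_1$ of $C$. Its normalization with its special points is $F^e\circ\pi_K$, where $K=J\cup\{\bu',\star'\}$, so it has varying moduli. Exactly one node on $C_1$ is not in $A$, and both branches of that node lie on $C_1$.

Through $\eta'$, the component $C_1$ comes from some piece $P'$. Pieces which are constant or pulled back from $\Mb_{1,1}$ do not vary along $\delta_{irr}$, so $P'$ is standard as well. Hence exactly one node on $C_1$ is not in $A'$, and both its branches lie on $C_1$. As $A\cap A'=\emptyset$, no node joins $C_1$ to another component. So $C=C_1$, the piece $P=P'$ is the only one, and $|A|\leq 1$.

The set $K$ consists of the markings of $Y_2$ whose motion changes the moduli of the pointed normalization of $C$. Computing it through $\eta'$ shows that it contains $\bu$ and $\star$. Hence $J=I\cup\{\bu,\star\}$ with $I\subseteq N$.

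Suppose $A=\emptyset$, so that $f\circ\xi=P$ and $h=g-1$. For $g\geq 3$ we get $f_0\circ\xi=F^e\circ\pi_\emptyset$, contradicting the previous paragraph applied to $f_0$. For $g=2$ the non-constant family $f_0$ contradicts Lemma \ref{degenerate}.

So $A=\{a\}$ and $h=g$. It remains to see that $a$ joins the markings $\bu,\star$ of $P$. This is clear if $I=\emptyset$. Otherwise $|K|\geq 5$, and a general curve with $|K|$ general points has no non-trivial automorphism permuting them. The labelings of the special points given by $\eta$ and $\eta'$ thus agree. Since $a\notin A'$, it is the node created by $\eta'$, and its branches are $\bu$ and $\star$.
\end{proof}

The next proposition takes the place of Royden's theorem.

\begin{Proposition}\label{rigid}
If $f:\Mb_g\to\Mb_g$ is generically smooth and $f\circ\xi\cong F^e\circ\xi$, then $f\cong F^e$.
\end{Proposition}
\begin{proof}
Here $A=\{a\}$ and $\nu_a=q(\psi_\bu+\psi_\star)$, so $m_a\geq q$ by \eqref{Ea}. At a general point $x\in\Delta_{00}$ let $s,s'$ be equations of the two branches, with $a$ persisting along $\{s=0\}$. On $\{s'=0\}$ the family is isomorphic to $F^e$, and $a$ does not persist by Lemma \ref{share}. So $t_a$ restricts there to a unit times $s^q$. Hence $m_a=q$ and $E_a=0$. That is, $t_a$ is a unit times $s^q$ at every point of $Y$.

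Put $f_1=F^e$ and $f_2=f$, and fix an isomorphism $f_1\circ\xi\cong f_2\circ\xi$. It allows us to lift $f_1$ and $f_2$, locally on the formal neighborhood of $Y$, to one \'etale chart of $\Mb_g$, so that the two lifts agree on $Y$. Choose coordinates $t_1,\dots,t_{3g-3}$ on the chart such that the first ones are the smoothing parameters, with $t_1$ that of $a$. Let $Y^\circ\subset Y$ be the locus of irreducible curves with at most one node. Along $Y^\circ$ define
$$d_i=\frac{f_2^*t_i}{f_1^*t_i}-1\ \text{ if $t_i$ is a smoothing parameter},\qquad d_i=f_2^*t_i-f_1^*t_i\ \text{ otherwise}.$$
These functions are regular, by the first paragraph applied to each branch. The ideal $\mathcal{J}$ they generate does not depend on the coordinates.

At $x$ the fixed isomorphism gives two identifications of the curves $f_1(x)$ and $f_2(x)$, one from each branch. They differ by an automorphism of a general two-nodal irreducible curve fixing each node. This is the identity or, for $g=2$, the hyperelliptic involution, which acts trivially on the deformation space. So both branches lead to the same pair of lifts and the same ideal at $x$. In particular the lifts agree on $\{ss'=0\}$.

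The restriction of $f_2^*t_1/f_1^*t_1$ to $Y$ is a well defined regular function on all of $Y$, hence a constant. The ratio equals $1$ on $\{s'=0\}$, so this constant is $1$. Thus $\mathcal{J}$ vanishes along $Y$.

Suppose $\mathcal{J}\neq 0$, and let $r\geq 1$ be its order of vanishing along $Y$. At $x$ we have $\mathcal{J}\subseteq(ss')^r$. Modulo $s^{r+1}$ the $d_i$ are the components of a logarithmic derivation. They define over $Y^\circ$ a non-zero map
$$(F^e\circ\xi)^*\Omega(\log\delta)\longrightarrow\mathcal{O}\big(r(\psi_\bu+\psi_\star-\delta_{irr})\big).$$
This map extends to $Y$ if we allow poles along the boundary divisors other than $\delta_{irr}$. Its source is nef by (d), so its target has non-negative degree on general complete intersection curves, and hence on $\theta$. This contradicts Lemma \ref{witten}.

So $\mathcal{J}=0$. The two families are isomorphic over a formal neighborhood of a point, hence at the geometric generic point, and we conclude by Lemma \ref{sc}(i).
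\end{proof}

\begin{Theorem}\label{g2}
For $g\geq 2$, every non-constant generically smooth family over $\Mb_{g,n}$ is standard.
\end{Theorem}
\begin{proof}
By Proposition \ref{restriction} we have $f\circ\xi\cong F^e\circ\pi_I\circ\xi$. So $f_0$ descends to an endomorphism of $\Mb_g$, which is $F^e$ by Proposition \ref{rigid}.

Let $C$ be the geometric generic curve of genus $g$. The marking of $f$ indexed by $i\in I$ is a rational map $y_i:C^n\dashrightarrow C^{(q)}$. The family obtained by retaining only this marking factors through $\pi^l$ for $l\neq i$, and not through $\pi^i$, as we see on $Y$. So $y_i$ is a non-constant function of $x_i$ alone. A non-constant morphism between curves of the same genus $g\geq 2$ is a power of Frobenius followed by an isomorphism, and distinct Frobenius twists of $C$ are not isomorphic. Hence $y_i=\sigma_i(x_i^{(q)})$ with $\sigma_i\in\Aut(C^{(q)})$.

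For $g\geq 3$ the $\sigma_i$ are trivial. For $g=2$ each of them is trivial or the hyperelliptic involution, and they all coincide, because $f$ agrees with $F^e\circ\pi_I$ at a general point of $\xi(Y)$. In both cases $f\cong F^e\circ\pi_I$ by Lemma \ref{sc}(i).
\end{proof}

\begin{proof}[Proof of the main Theorem and its Corollary]
By Theorems \ref{g0}, \ref{g1} and \ref{g2}, every $\Mb_{g,n}$ has property (T). The Theorem follows from Lemma \ref{sc}(ii) and Lemma \ref{product}.

A dominant morphism with target of dimension at least two is generically smooth and does not factor through a curve, so it is standard. It is an automorphism exactly when $q=1$ and $|I|=n$. The group $S_n$ acts faithfully if $2g-2+n\geq 3$. It acts trivially on $\Mb_{1,2}$, since any two points of a genus one curve are exchanged by an involution.
\end{proof}

\section{Endomorphisms of $\Mc_{g,n}$}\label{sectioncoarse}
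In this section $k=\mathbb{C}$.

\begin{Theorem}\label{coarse}
If $2g-2+n\geq 3$, every surjective morphism $\varphi:\Mc_{g,n}\to\Mc_{g,n}$ is a permutation of the markings.
\end{Theorem}
\begin{proof}
It is enough to lift some iterate of $\varphi$ to the stack. That iterate is then an automorphism by the Corollary in the Introduction. So $\varphi$ is an automorphism too, and $\Aut(\Mc_{g,n})\cong S_n$ by \cite{Ma}. For $g=0$ the stack is the coarse space, so let $g\geq 1$.

The morphism $\varphi$ is finite, because $\varphi_*$ is surjective, hence injective, on numerical classes of curves. The map $\Mb_{g,n}\to\Mc_{g,n}$ is generically an isomorphism. In codimension one it is ramified, with index two, only along the following divisors \cite[Chapter XII, \S2]{ACG}: the divisor $\Delta_{ell}$ of unmarked elliptic tails, the Weierstrass divisor of $\Mc_{2,1}$, and the hyperelliptic divisor of $\Mc_3$. We claim that, after replacing $\varphi$ by an iterate, each of these divisors is its own preimage.

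Consider the prime divisors on which some big and nef class fails to be big. They lie in the boundary by \cite[Theorem 0.9]{GKM}, so they form a finite set. This set contains $\Delta_{ell}$, as one sees from $\psi_1$ if $n\geq 1$ and from $\lambda$ if $n=0$. It contains all the components of the preimage of each of its members. Therefore $\varphi^{-1}$ permutes it, which proves the claim for $\Delta_{ell}$. The effective cones of $\Mc_{2,1}$ and $\Mc_3$ are simplicial and spanned by three rigid divisors, namely the two boundary divisors and the Weierstrass or hyperelliptic divisor \cite{Ru}. Since $\varphi^*$ permutes the extremal rays, the claim follows for these as well.

Locally, the composition $\Mb_{g,n}\to\Mc_{g,n}\xrightarrow{\varphi}\Mc_{g,n}$ is a quasi-finite map $V\to U/G$, where $V$ and $U$ are smooth charts and $G$ acts faithfully. By the claim, each branch divisor of $U\to U/G$ pulls back to $V$ with even multiplicities. So the normalized pull-back of this cover to $V$ is unramified in codimension one, and by purity it is a $G$-torsor. This gives a lift $V\to[U/G]$. The local lifts are unique up to unique isomorphism because the generic stabilizer is trivial, so they glue.
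\end{proof}

\begin{Remark}\label{false}
The main Theorem does not hold for coarse spaces without a bound on $h$. Let $C$ be a curve of genus at least two with a faithful action of $S_d$, and let $x\in C$ have trivial stabilizer. Given $(E_1,\dots,E_d)\in\Mc_{1,1}^{\,d}$, attach $E_{\sigma(1)}$ to $C$ at $\sigma x$ for each $\sigma\in S_d$. This defines a finite morphism $\PP^d=\Mc_{1,1}^{\,d}/S_d\to\Mc_h$. Composing with a finite morphism $\Mc_{g,n}\to\PP^d$ gives a finite morphism $\Mc_{g,n}\to\Mc_h$ in which only elliptic tails vary. For $g\geq 2$ it is not of the form described in the Theorem.
\end{Remark}

\end{document}
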